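\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{para}[lemma]{}
\numberwithin{equation}{lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Cor}{Cor}

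\title{Euler characteristics and norm groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a function field in $d$ variables over a finite field, or over a perfect pseudo algebraically closed field of any characteristic. We show that for every proper $K$-scheme $Z$, the Euler characteristic of any coherent sheaf on $Z$ kills the quotient of the Milnor group $K_d(K)$ by the norms from closed points of $Z$. Thus $K$ has Wittenberg's strong $C_1^d$ property, also at the characteristic. The proof rests on a valuative criterion for a symbol to be a sum of norms, which is tested on tame valued fields. As an application, we obtain the Kato--Kuzumaki conjecture for function fields over perfect pseudo algebraically closed fields.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $K$ be a field and $Z$ a $K$-scheme locally of finite type. The \emph{norm group} $N_q(Z/K)$ is the subgroup of the Milnor $K$-group $K_q(K)$ generated by the norms from all finite extensions $L/K$ with $Z(L)\neq\emptyset$. For $q=0$ it is generated by the index of $Z$. Kato and Kuzumaki \cite{KK} say that $K$ is $C_i^q$ if $N_q(Z/L)=K_q(L)$ for every finite extension $L/K$ and every hypersurface $Z\subset\PP^r_L$ of degree $e$ with $e^i\le r$. They conjectured that this holds exactly when $K$ has dimension at most $i+q$. There are counterexamples built by transfinite induction \cite{Mer,CTM}, and the problem is now to decide the conjecture for the fields of geometry and arithmetic.

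For $i=1$, Wittenberg \cite{Wit} introduced a stronger property, which concerns all proper schemes. The field $K$ is \emph{strongly $C_1^q$} if
\[
\chi(Z,\cE)\cdot K_q(L)\subset N_q(Z/L) \tag{1}\label{eq:strong}
\]
for every finite extension $L/K$, every proper $L$-scheme $Z$ and every coherent sheaf $\cE$ on $Z$. This implies $C_1^q$, since a hypersurface of degree $e\le r$ has $\chi(\cO)=1$. With $q=0$, it holds for finite fields and for perfect pseudo algebraically closed (PAC) fields \cite[\S3]{Wit}. It holds for higher local fields away from the residue characteristic \cite[Corollaire 4.7]{Wit}, and for $\Q_p$ with $q=1$ by work of Gambardella and Kartas \cite{GK}. It is not governed by cohomological dimension alone: the field $\mathbf{C}(x,y)$ is $C_1^1$ by \cite{Izq}, but not strongly $C_1^1$ by \cite[Remarque 7.6]{Wit}.

Over global fields, norm groups are controlled by a local-global principle of Kato and Saito \cite{KS}, which comes from class field theory; see \cite[\S6]{Wit} and \cite{Izq}. We know of no earlier result on \eqref{eq:strong} with $q=d$ for function fields in $d\ge2$ variables over a finite field.
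\medbreak

We prove \eqref{eq:strong} in any number of variables, with no restriction on the primes or on the singularities of $Z$.

\begin{theorem}[Theorem \ref{thm:strong}]\label{intro1}
Let $k$ be a finite field or a perfect PAC field, and let $K/k$ be finitely generated of transcendence degree $d$. Then $K$ is strongly $C_1^d$.
\end{theorem}

For instance, $N_d(Z/K)=K_d(K)$ if $Z$ is a curve of genus two, an Enriques surface, or a smooth proper rationally connected variety in characteristic zero.

Theorem \ref{intro1} follows from a criterion which applies to arbitrary schemes. Call a \emph{test field} a perfect henselian valued field, of any rank, which has PAC residue field and trivial inertia group. Test fields are tame in the sense of \cite{Kuh} and have cohomological dimension at most one.

\begin{theorem}[Theorem \ref{thm:criterion}]\label{intro2}
Let $k$ be as above, let $F=k(t_1,\dots,t_q)$, and let $Y$ be an $F$-scheme locally of finite type. If $Y$ has a zero-cycle of degree one over every test field containing $F$, then $\{t_1,\dots,t_q\}\in N_q(Y/F)$.
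\end{theorem}

The same criterion gives all the properties $C_i^q$.

\begin{theorem}[Theorem \ref{thm:KK}]\label{intro3}
Let $k$ be a perfect PAC field which is not algebraically closed, and let $K/k$ be finitely generated of transcendence degree $d$. Then $K$ is $C_i^q$ if and only if $i+q\ge d+1$.
\end{theorem}

For algebraically closed $k$ the conjecture was proved by Izquierdo \cite{Izq} (see also \cite[\S3]{GK}), and we take from him the idea of working over the subfield generated by the entries of a symbol. Results for function fields over local fields are in \cite{ILA,Gam}. Tame fields were brought into this subject by Kartas \cite{Kar} and Gambardella--Kartas \cite{GK}, who used them for iterated Laurent series fields. Our Proposition \ref{prop:index} is a case of their results. We obtain nothing for function fields over $p$-adic fields or number fields.
\medbreak

Theorem \ref{intro2} reduces formally to the case of one variable over a test field $M$. There we attach to a point $a\in\PP^1(M)$ the class of $t-a$ modulo norms and constants, which we call its colour, and we have to show that $0$ and $\infty$ have the same colour. We extend the colouring to sections of $G_{M(t)}\to G_M$ that land in a decomposition group, and we follow the colour along the segment of valuations which joins $0$ to $\infty$. The paper is arranged as follows.
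\begin{enumerate}
\item Sections \ref{sec:test} and \ref{sec:norm} contain preliminaries on test fields and on norm groups.
\item Sections \ref{sec:colour}--\ref{sec:const} treat one variable.
\begin{enumerate}
\item Section \ref{sec:colour} defines the colour of a section and computes it by Kummer theory on Jacobians.
\item Section \ref{sec:gauss} compares sections at one valuation, and Section \ref{sec:segment} compares sections at nearby valuations.
\item Section \ref{sec:const} shows that the dependence of the colour on the section is measured by an \'etale cover of the projective line, and is therefore trivial.
\end{enumerate}
\item Section \ref{sec:main} deduces the three theorems.
\end{enumerate}

\section{Test fields}\label{sec:test}

Valuations are written additively. They have arbitrary rank and may be trivial. For a field $E$ we put $G_E=\Aut(\ol E/E)$. If $E$ is perfect and $\ell$ is a prime, $E_\ell$ denotes the fixed field of an $\ell$-Sylow subgroup of $G_E$.

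\begin{para}\label{para:PAC}
A field is PAC if every geometrically integral variety over it has a rational point. We use the following facts from \cite[Chapter 11 and Theorem 23.1.1]{FJ}. Algebraic extensions of PAC fields and infinite algebraic extensions of finite fields are PAC. A PAC field is infinite, has projective absolute Galois group, and is existentially closed in every regular extension. Every perfect field has a regular extension which is perfect and PAC and has free absolute Galois group.
\end{para}

\begin{defn}
A \emph{test field} is a perfect field $M$ with a henselian valuation $v$ such that the residue field $\kappa$ is PAC and $G_M\to G_\kappa$ is an isomorphism.
\end{defn}

We write $\cO$ for the valuation ring, $\Gamma$ for the value group, and $\ol\cO$ for the valuation ring of $\ol M$. All finite extensions of $M$ are unramified. Hence $\Gamma$ is divisible and $M$ is tame. Algebraic extensions of test fields are test fields.

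\begin{lemma}\label{lem:exist}
Let $E$ be a valued field with residue field $\lambda$, and let $\kappa\supset\lambda$ be a perfect PAC field. Then $E$ has a valued extension which is a test field with residue field $\kappa$ and which is algebraic over a purely transcendental extension of $E$ with its Gauss valuation.
\end{lemma}

\begin{proof}
After adjoining variables which lift a transcendence basis, we may assume that $\kappa/\lambda$ is algebraic. A decomposition group $D\subset G_E$ surjects onto $G_\lambda$. As $G_\kappa$ is projective, the inclusion $G_\kappa\subset G_\lambda$ lifts to $D$. Take the fixed field of the lift in $\ol E$.
\end{proof}

\begin{thm}[Kuhlmann, Knaf--Kuhlmann]\label{thm:kuh}
Let $M$ be a test field and $(E,w)$ a valued extension of $M$ with residue field $\lambda$.
\begin{enumerate}
\item If $\lambda/\kappa$ is regular, then the field $M$ is existentially closed in $E$.
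\item Suppose that $E/M$ is finitely generated and has a transcendence basis $(x_i,y_j)$ such that the $w(x_i)$ form a basis of $w(E^\times)/\Gamma$ and the residues of the $y_j$ form a separating transcendence basis of $\lambda/\kappa$. Then the valuation ring of $E$ is a localization of an \'etale algebra over the valuation ring of $M(x_i,y_j)$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) If $v$ is trivial, then $E$ is a regular extension of the PAC field $M$. Otherwise $\Gamma$ is existentially closed in $w(E^\times)$ and $\kappa$ is existentially closed in $\lambda$, so \cite[Theorem 1.4]{Kuh} applies. (2) By \cite[Theorem 3.4]{KnK}, $E$ lies in the strict henselization of $M(x_i,y_j)$. This is equivalent to the assertion by \cite[Chapitre X, Th\'eor\`eme 1]{Ray}.
\end{proof}

The next statement follows from \cite[Proposition 3.3]{Wit} and the transfer theorem for the strong $C_1^0$ property in \cite{GK}. We include a proof, which follows their method.

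\begin{prop}\label{prop:index}
Let $M$ be a test field such that $G_M$ is a pro-$\ell$ group. Then the index of a proper $M$-scheme $Z\ne\emptyset$ divides $\chi(Z,\cE)$ for every coherent sheaf $\cE$. In particular $M$ is a $C_1$ field.
\end{prop}

\begin{proof}
The index is the least degree $m$ of a closed point, and it is a power of $\ell$. Suppose $m\nmid\chi(Z,\cE)$. By d\'evissage there is an integral closed subscheme $Y\subset Z$ with $m\nmid\chi(\cO_Y)$. Take one of least dimension. Then $\chi(\cO_{Y'})\equiv\chi(\cO_Y)\bmod m$ for every proper birational morphism $Y'\to Y$ with $Y'$ integral.

Consider the cofiltered system of integral projective flat $\cO$-schemes $\cY$ with generic fibre such a $Y'$. They are finitely presented \cite[Tag 053E]{Stacks}, so $m\nmid\chi(\cO_{\cY_\kappa})$. By d\'evissage again, $\cY_\kappa$ has an integral closed subscheme whose normalization $X$ satisfies $m\nmid\chi(\cO_X)$. The degree of $H^0(X,\cO_X)$ over $\kappa$ is a power of $\ell$ dividing $\chi(\cO_X)$, so it is less than $m$.

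Let $S(\cY)$ be the set of points of $\cY_\kappa$ in whose residue field the algebraic closure of $\kappa$ has degree less than $m$. We have shown that it is non-empty. It is closed in the constructible topology, and the transition maps preserve these sets. Hence $\varprojlim S(\cY)\ne\emptyset$. An element of the limit is a valuation of $M(Y)$ extending $v$ in whose residue field the algebraic closure $\kappa'$ of $\kappa$ has degree less than $m$. The henselization of $M(Y)$ contains the extension $M'/M$ with residue field $\kappa'$. By Theorem \ref{thm:kuh}(1) we get $Y(M')\neq\emptyset$, a contradiction.
\end{proof}

\section{Norm groups}\label{sec:norm}

We use the transitivity of the norm in Milnor $K$-theory, the projection formula, and base change: for $L/F$ finite and $E/F$ arbitrary, the image of $N_{L/F}(\beta)$ in $K_q(E)$ is a sum of norms from the residue fields of $L\otimes_FE$. See \cite[Chapter 7]{GS}.

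A class of field extensions of $F$ is \emph{existential} if it has the form $\{E\mid Y(E)\ne\emptyset\}$ for an $F$-scheme $Y$ locally of finite type. We then say that $Y$ \emph{represents} it. A class is existential if each member contains a finitely generated $F$-algebra $A$ such that all fields over $A$ belong to the class.

\begin{lemma}\label{lem:classes}
The following classes of extensions $E/F$ are existential. All schemes are locally of finite type over the fields indicated.
\begin{enumerate}
\item For an $F$-scheme $Y$ and $m\in\Z$, those $E$ such that $Y_E$ has a zero-cycle of degree $m$.
\item For an $F(t)$-scheme $Y$, those $E$ such that $t\in N_1(Y_{E(t)}/E(t))$.
\item For $K/F$ finitely generated and a $K$-scheme $Z$, those $E$ such that $Z$ has a point over the residue field of each minimal prime of $K\otimes_FE$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The points of a zero-cycle spread out to points of $Y$ with values in finite free algebras over some $A\subset E$.

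(2) Let $A(t)$ be the localization of $A[t]$ at the monic polynomials. Then $E(t)$ is the union of the $F(t)$-algebras $A(t)$, and a map $A\to E'$ to a field extends to $A(t)\to E'(t)$. A relation $t=\prod N_{L_j/E(t)}(g_j)$ spreads out to a relation between the norms of units in finite free $A(t)$-algebras $B_j$ with $Y(B_j)\neq\emptyset$. Finally, a norm from a finite $E'(t)$-algebra is a product of norms from its residue fields.

(3) Let $X$ be a variety with function field $K$. The given points involve only finitely many affine open subschemes of $Z$. After shrinking $X$, these spread out over $X$, and the points define a section over a dense locally closed subscheme of $X_E$. This subscheme and the section spread out over some $A\subset E$. After localizing $A$, the subscheme is dense in every fibre of $X_A\to\Spec A$.
\end{proof}

We write $Y^{(m)}$ for a scheme representing the class in (1). The projection formula gives
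\begin{equation}\label{eq:Ym}
m\cdot N_q(Y^{(m)}/F)\subset N_q(Y/F).
\end{equation}

\section{Colours of local sections}\label{sec:colour}

\begin{para}\label{para:setup}
From here up to Proposition \ref{prop:zero-infty} we fix the following data.
\begin{itemize}
\item A test field $M$ with $\Gamma\neq0$ such that $G=G_M$ is a free profinite group. We put $F=M(t)$.
\item An $F$-scheme $Y$, locally of finite type, which has a point over every test field containing $F$.
\item An abelian group $Q$ killed by an integer $n\geq 1$, and a homomorphism $c\colon\Div(\PP^1_M)\to Q$ such that
\begin{equation}\label{eq:c}
c(\divi N_{E/F}(g))=0\quad\text{if $E/F$ is finite, $Y(E)\neq\emptyset$ and $g\in E^\times$.}
\end{equation}
\end{itemize}
Let $G'\subset G$ be an open subgroup with fixed field $M'$. Then $M'$, $Y_{M'(t)}$ and the composite of $c$ with the pushforward $\Div(\PP^1_{M'})\to\Div(\PP^1_M)$ are data of the same kind. We refer to them by the words \emph{over $G'$}.

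Put $\Pi=G_F$ and $\ol\Pi=\ker(\Pi\to G)$. All valuations of $\ol F$ are understood to extend the valuation $v$ of $\ol M$. For such a valuation $w$, let $D_w\subset\Pi$ be its decomposition group and $\ol D_w=D_w\cap\ol\Pi$. For a finite extension $E\subset\ol F$ of $F$, let $C_E$ be the smooth projective curve with function field $E$. It comes with a map $t\colon C_E\to\PP^1_M$.
\end{para}

\begin{defn}\label{def:colour}
A \emph{section at $w$} is a continuous homomorphism $s\colon G\to D_w$ which splits $\Pi\to G$. A \emph{local section} is a section at some $w$. Let $M_s\subset\ol F$ be the fixed field of $s(G)$. We call $s$ \emph{admissible} if $Y(M_s)\neq\emptyset$. We say that $s$ \emph{has colour} $\gamma\in Q$ if there is a finite subextension $E$ of $M_s/F$ with $c(t(z))=\gamma$ for all $z\in C_E(M)$. Such an $E$ is a \emph{witness}.
\end{defn}

The field $M_s$ is henselian and regular over $M$, so its residue field is regular over $\kappa$. By Theorem \ref{thm:kuh}(1), $C_E(M)\neq\emptyset$ for every finite subextension $E$ of $M_s/F$. Hence $s$ has at most one colour, which we denote by $c(s)$. If $E$ is a witness for $s$, then every local section with image in $G_E$ has the colour $c(s)$. Conjugation by $\ol\Pi$ preserves colours and admissibility.

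\begin{para}\label{para:kummer}
Let $E/F$ be finite with $Y(E)\neq\emptyset$, and suppose given a point $z_0\in C_E(M)$. Let $J$ be the Jacobian of $C_E$, let $H=J[n](\ol M)$, and let $\delta\colon J(M)\to H^1(G,H)$ be the boundary map of
\[
0\to H\to J(\ol M)\xrightarrow{\,n\,}J(\ol M)\to0.
\]
As $M$ is perfect, this makes sense for every $n$, and $\ker\delta=nJ(M)$. By \eqref{eq:c}, the map $c\circ t_*$ induces a homomorphism $\psi\colon\delta(J(M))\to Q$. If $\psi'$ is the corresponding map over $G'$, then $\psi'=\psi\circ\Cor$, since $\delta$ commutes with corestriction.

Let $\eta\in C_E(E)$ be the generic point. Choose $\xi\in J(\ol F)$ with $n\xi=[\eta-z_0]$, and define a cocycle $b\colon G_E\to H$ by $b(g)=g\xi-\xi$. Since $\ol\Pi$ acts trivially on $H$, we have
\begin{equation}\label{eq:b}
b(hg)=b(h)+b(g)\quad\text{for }h\in\ol\Pi\cap G_E,\ g\in G_E.
\end{equation}
\end{para}

\begin{lemma}\label{lem:affine}
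In the situation of \ref{para:kummer}, let $s$ be a local section with image in $G_E$. Then $[b\circ s]\in\delta(J(M))$, and $s$ has colour
\[
c(s)=c(t(z_0))+\psi([b\circ s]).
\]
In particular every admissible local section has a colour.
\end{lemma}

\begin{proof}
Put $a=b\circ s$. Let $J^a$ be the twist of $J$ with Galois action $x\mapsto gx-a(g)$. Multiplication by $n$ defines an $M$-morphism $J^a\to J$, and $\delta$ takes the value $[a]$ on the image of $J^a(M)$. The point $\xi$ lies in $J^a(M_s)$, hence in $J^a(E')$ for a finite subextension $E'$ of $M_s/E$. It defines a morphism $C_{E'}\to J^a$ over the map $z\mapsto[z-z_0]$ on $C_E$. Thus $\delta([z-z_0])=[a]$ for every $z$ in the image of $C_{E'}(M)\neq\emptyset$, and $E'$ is a witness for the stated colour.
\end{proof}

\section{Valuations of Gauss type}\label{sec:gauss}

We say that a valuation $w$ of $\ol F$ is \emph{of Gauss type} if its residue field is transcendental over $\kappa$ and $D_w\to G$ is surjective. The second condition means that the residue field of $w|_F$ is regular over $\kappa$.

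The following lemma is the only place where we use test fields that are transcendental over $F$. Its first step is Noether's construction of a generic Galois extension.

\begin{lemma}\label{lem:witness}
Let $w$ be of Gauss type and $L/F$ a finite Galois extension. There is a finite extension $E\subset \ol F$ of $F$ with $Y(E)\neq\emptyset$ such that $D_w\cap G_E$ and $D_w$ have the same image in $\Gal(L/F)\times G$. Consequently every section at $w$ is congruent modulo $G_L$ to a section with image in $D_w\cap G_E$.
\end{lemma}

\begin{proof}
The last assertion follows from the first, since $G$ is projective.

Let $P\subset\Gal(L/F)$ be the image of $D_w$. Let $\lambda$ be the residue field of $w|_L$ and $\kappa_L$ its field of constants, that is, the algebraic closure of $\kappa$ in $\lambda$. The field $\lambda^P$ is purely inseparable over the residue field of $F$, so $\kappa_L^P=\kappa$. Give $L(y)=L(y_g\mid g\in P)$ the Gauss valuation, and let $P$ act on it through its action on $L$ and by permuting the variables. The action on the residue field $\lambda(y)$ is faithful. Hence $L(y)$ is an unramified extension of $E_0=L(y)^P$, with residual Galois group $P$.

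By \ref{para:PAC} and Lemma \ref{lem:exist}, $E_0$ lies in a test field whose residue field is regular over the perfect hull of $\lambda(y)^P$. The scheme $Y$ has a point over a finitely generated subextension $E_1/E_0$ of this field. We can take $E_1$ finite over a Gauss extension of $E_0$, so that $E_1/M$ and its residue extension have the same transcendence degree. By the choice of the residue field, $E_1'=E_1\otimes_{E_0}L(y)$ is an unramified field extension of $E_1$ with residual Galois group $P$. The residue fields of $E_1$ and $E_1'$ have fields of constants $\kappa$ and $\kappa_L$ respectively.

By Theorem \ref{thm:kuh}(2) there is a smooth integral affine $\cO$-scheme $U$ with integral special fibre such that the valuation ring of $E_1$ is the local ring of $U$ at the generic point of $U_\kappa$. After shrinking $U$, the extension $E_1'/E_1$ comes from a $P$-torsor $U'\to U$. Choose $u\in F$ with transcendental residue. Choose $f\in L$ with $w(f)\ge0$ which has negative value at all other extensions to $L$ of the Gauss valuation of $M(u)$. Shrinking $U$ again, we may assume that
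\[
u\in\cO(U),\qquad f\in\cO(U'),\qquad L\subset\cO(U')\otimes_{\cO[u]}M(u),
\]
and that $Y$ has a point over the $F$-algebra $\cO(U)\otimes_{\cO[u]}M(u)$.

Suppose that $\dim U_\kappa\geq2$, and embed $U$ in an affine space. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou}, a general hyperplane over the infinite field $\kappa$ cuts $U_\kappa$ transversally, and its inverse image in each geometric component of $U'_\kappa$ is irreducible. It also meets two given fibres of $u$, so $u$ is non-constant on the hyperplane section. Lift the hyperplane to $\cO$ and repeat, until the relative dimension is one.

Localize the resulting relative curve and its $P$-torsor at the generic point of the special fibre. We obtain an unramified extension $E'/E$ of valued fields with residual Galois group $P$, where the residue fields again have fields of constants $\kappa_L$ and $\kappa$. The residue of $u$ is transcendental. Hence $E$ is a finite extension of $F$ with $Y(E)\neq\emptyset$, and $E'$ contains $L$ compatibly with the action of $P$. The valuation induced on $L$ is $w|_L$, because $f$ is integral. So we can embed $E'$ in $(\ol F,w)$ over $L$ as a valued field. The image of $D_w\cap G_E$ in $P\times G$ is then the whole fibre product $P\times_{\Gal(\kappa_L/\kappa)}G$, and this contains the image of $D_w$.
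\end{proof}

\begin{lemma}\label{lem:descent}
Let $w$ be of Gauss type and $\Pi_0\subset\Pi$ an open normal subgroup. Suppose that, over every sufficiently small open subgroup $G'\subset G$, all admissible sections $G'\to D_w\cap\Pi_0$ have the same colour. Then any two admissible sections $s,s'\colon G\to D_w$ which are congruent modulo $\Pi_0$ have the same colour.
\end{lemma}

\begin{proof}
Choose $L/F$ finite Galois such that $G_L$ lies in $\Pi_0$ and fixes witnesses for $s$ and $s'$. Let $E$ be given by Lemma \ref{lem:witness}. Changing $s$ and $s'$ modulo $G_L$ does not change their colours, so we may assume that their images lie in $D_w\cap G_E$. We use the notation of \ref{para:kummer} for $E$.

The subgroup $A=b(\ol D_w\cap G_E\cap\Pi_0)$ of $H$ is stable under $G$. By \eqref{eq:b}, the cocycle $a=b\circ s-b\circ s'$ has values in $A$. By Lemma \ref{lem:affine} we must show that $\psi([a])=0$.

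Take $G'$ as in the hypothesis, and so small that $s(G')\subset\Pi_0$. Since $G$ has cohomological dimension at most one, $\Cor\colon H^1(G',A)\to H^1(G,A)$ is surjective. Write $[a]=\Cor[a']$ for a cocycle $a'\colon G'\to A$. Consider the homomorphism
\[
D_w\cap G_E\cap\Pi_0\longrightarrow H\rtimes G,\qquad g\mapsto(b(g),g|_{\ol M}).
\]
Its image contains that of the homomorphism $G'\to H\rtimes G$, $g\mapsto(a'(g)+b(s(g)),g)$. By projectivity the latter lifts to a section $s''\colon G'\to D_w\cap G_E\cap\Pi_0$. Lemma \ref{lem:affine} over $G'$ and the hypothesis give
\[
\psi([a])=\psi'([a'])=c(s'')-c(s|_{G'})=0.\qedhere
\]
\end{proof}

\section{Segments of valuations}\label{sec:segment}

\begin{para}\label{para:cuts}
Let $I$ be a closed interval in $\Gamma\cup\{\pm\infty\}$. A \emph{cut} of $I$ is a partition into two non-empty sets $I^-<I^+$. We use the following principle.
\begin{quote}
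Let $\gamma$ be a function on $I$. If for every cut there are $\rho^\pm\in I^\pm$ such that $\gamma$ is constant on $[\rho^-,\rho^+]$, then $\gamma$ is constant.
\end{quote}
Otherwise the set of all $\rho$ such that $\gamma$ is constant on $[\min I,\rho]$ would be the lower half of a cut violating the hypothesis.

Since $\Gamma$ is divisible, each cut is realized by the value of $x$ under exactly one valuation of $\ol M(x)$ extending $v$. We call an element of an ordered group containing $\Gamma$ \emph{infinitesimal} if its absolute value is smaller than every positive element of $\Gamma$. Suppose that $w(x)-\rho$ is non-zero and infinitesimal for some $\rho\in\Gamma$. Let $w^\flat$ be the coarsening of $w$ by the subgroup of infinitesimal elements. It restricts on $\ol M(x)$ to the Gauss valuation
\[
\sum a_ix^i\mapsto\min_i\,(v(a_i)+i\rho).
\]
Every section at $w$ is also a section at $w^\flat$.
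\end{para}

\begin{lemma}\label{lem:move}
Let $s$ be a section at $w$, and let $x\in\ol F^\times$ with $w(x)\notin\Gamma$.
\begin{enumerate}
\item The section $s$ is admissible.
\item Let $E$ be a finite subextension of $M_s/F$, and let $R$ be a finitely generated $\ol\cO$-subalgebra of the valuation ring of $w$. There are $\rho^-<w(x)<\rho^+$ in $\Gamma\cup\{\pm\infty\}$, each of them in $\Gamma$ if $\Gamma$ has an element on that side of $w(x)$, with the following property. For every $\rho\in\Gamma\cap[\rho^-,\rho^+]$ there are a valuation $w'$ and a section $s'$ at $w'$ such that $s'(G)\subset G_E$, the valuations $w$ and $w'$ have the same centre on $R$, and $w'(x)-\rho$ is non-zero and infinitesimal.
\item Suppose that $w(x)>\Gamma$ or $w(x)<\Gamma$, so that $w$ refines a place of $\ol F/\ol M$. Then the value $a$ of $t$ at this place lies in $\PP^1(M)$, and $c(s)=c(a)$.
\end{enumerate}
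\end{lemma}

\begin{proof}
(1) By Abhyankar's inequality the residue field of $w$ is algebraic over $\kappa$. Hence $M_s$ has residue field $\kappa$ and is a test field.

(2) We have $\ol F=M_s\ol M$, so we may enlarge $E$ until $E\ol M$ contains $x$ and $R$. The value group of $E$ is $\Gamma\oplus\Z w(y)$ for some $y\in E$, and that of $E\ol M$ is the same. Thus $x=ay^mu$ with $a\in\ol M^\times$ and $w(u)=0$. We may assume $m>0$. Consider the normal schemes
\[
\cP=\Spec\cO[y/b^-,\,b^+/y],\qquad b^\pm\in M^\times,\quad v(b^-)<w(y)<v(b^+),
\]
where a generator is omitted if no such $b^\pm$ exists. Let $o\in\cP(\kappa)$ be the point at which the generators vanish. Since $\Gamma$ is divisible, the valuation ring of $M(y)$ is the filtered union of the rings $\cO_{\cP,o}$. By Theorem \ref{thm:kuh}(2), the valuation ring $\cO_E$ of $E$ is therefore a filtered union of rings $\cO_{U,o'}$ with fraction field $E$, where $U\to\cP$ is \'etale and $o'\in U(\kappa)$ lies over $o$. The valuation ring of $E\ol M$ is $\cO_E\otimes_\cO\ol\cO$. So we can choose $U$ such that the local ring $\cO_{U,o'}\otimes_\cO\ol\cO$ contains $R$, $u$ and $u^{-1}$.

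Put $\rho^\pm=v(a)+mv(b^\pm)$, or $\rho^\pm=\pm\infty$ if $b^\pm$ was omitted. Let $\rho=v(a)+m\sigma$ lie in $\Gamma\cap[\rho^-,\rho^+]$. Among the two valuations of $M(y)$ for which the value of $y$ is infinitesimally above or below $\sigma$, at least one is centred at $o$. It extends to a valuation of $E$ which is centred at $o'$ and has residue field $\kappa$. Let $w'$ be an extension to $\ol F$. Then $w'$ dominates $\cO_{U,o'}\otimes_\cO\ol\cO$, which gives the assertions on $R$ and $x$. The group $D_{w'}\cap G_E$ surjects onto $G$, so it receives a section $s'$.

(3) Let $E$ be a witness for $s$. The place defines a closed point of $C_E$. Its residue field is a finite extension of $M$ whose own residue field is $\kappa$, so it equals $M$. Thus $a\in t(C_E(M))$.
\end{proof}

The next lemma is where we use that the projective line is simply connected.

\begin{para}\label{para:model}
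Let $C\to\PP^1_{\ol M}$ be a connected ramified Galois cover with group $P$. By a \emph{good model} of $C$ we mean a proper semistable model $\cC$ over $\ol\cO$ to which the action of $P$ extends, such that the ramification points specialize to distinct smooth points, and such that no element of $P$ exchanges the two branches at a node. We identify the components of the special fibre with the valuations $\nu$ of $\ol M(C)$ which they define. Stabilizers in $P$ are denoted by subscripts.

Every residually transcendental valuation $\nu_0$ of $\ol M(C)/\ol M$ is a component of a good model. Indeed, embed $C$ in a product of projective lines by a $P$-stable family of functions, one of which has transcendental residue at $\nu_0$. Take the closure over $\ol\cO$ and mark the ramification points. By \cite[Theorems 1.1 and 1.5]{Tem}, this marked model has a unique stable modification, which is therefore equivariant. Finally, blow up each node $xy=\mu$ in the ideal $(x,y,\sqrt\mu)$.
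\end{para}

\begin{lemma}\label{lem:pi1}
Let $\cC$ be a good model. Suppose given homomorphisms $\theta_\nu\colon P_\nu\to Q$ for all components $\nu$, such that
\begin{enumerate}
\item $\theta_{g\nu}(ghg^{-1})=\theta_\nu(h)$ for $g\in P$ and $h\in P_\nu$;
\item $\theta_\nu$ and $\theta_{\nu'}$ agree on $P_e$ if the branches of the node $e$ lie on $\nu$ and $\nu'$;
\item $\theta_\nu$ vanishes on $P_z$ if the ramification point $z$ specializes to $\nu$.
\end{enumerate}
Then all $\theta_\nu$ are zero.
\end{lemma}

\begin{proof}
We may assume that $Q$ is finite. For one component $\nu$ in each orbit, take the trivial $Q$-torsor on its normalization, and let $P_\nu$ act on the factor $Q$ by translation through $\theta_\nu$. Inducing up to $P$, we get a $P$-equivariant $Q$-torsor on the normalization of the special fibre. By (1), each $P_\nu$ acts through $\theta_\nu$. By (2), the fibres at the two branches of a node $e$ can be glued $P_e$-equivariantly. Do this for one node in each orbit and transport the gluing by $P$. The resulting equivariant \'etale $Q$-torsor on the special fibre lifts to $\cC$, because $\cC$ is proper over a henselian ring \cite[Tag 0A48]{Stacks}.

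By (3), the stabilizer of every point of $C$ acts trivially on the fibre over that point. Hence the torsor on $C$ descends to an \'etale torsor on $\PP^1_{\ol M}$, which is trivial. So it has a $P$-invariant section over $C$. This section extends over the valuation ring of $\nu$, and therefore $\theta_\nu=0$.
\end{proof}

\section{Constancy of colours}\label{sec:const}

\begin{prop}\label{prop:gauss}
Let $w_0$ be of Gauss type. Then all admissible sections at $w_0$ have the same colour.
\end{prop}

\begin{proof}
By Lemma \ref{lem:descent} with $\Pi_0=\Pi$, it is enough to prove this over every sufficiently small open subgroup of $G$.

\emph{Step 1: a finite cover which determines the colours.}
Choose a finite extension $E_0/F$ with $Y(E_0)\neq\emptyset$ such that $C_{E_0}$ has a point over its field of constants. Let $b_0$ be the cocycle of \ref{para:kummer} for $E_0$ over this field. Choose $L/F$ finite Galois such that $G_L\subset G_{E_0}$ and $b_0$ vanishes on $G_L$. By Lemma \ref{lem:affine},
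\begin{equation}\label{eq:L}
\text{over each small $G'$, all local sections $G'\to G_L$ have the same colour.}
\end{equation}
Let $P=\Gal(L\ol M/\ol M(t))$. Choose a good model $\cC$ of the corresponding cover on which $w_0|_{L\ol M}$ is a component.

Now let $M'/M$ be any finite extension which contains the constants of $L$, and over which $\cC$, its components, its nodes with their branches, and the ramification points are defined. We prove the proposition over $G_{M'}$. To ease notation we rename $M'$ and $LM'$ as $M$ and $L$. Then $\Gal(L\ol M/F)=P\times G$. The \emph{type} of a section $s$ is the composite $\tau\colon G\to\Pi\to P$.

Let $\nu$ be a residually transcendental valuation of $L\ol M$ which is fixed by $G$, and let $\tau\colon G\to P_\nu$ be a continuous homomorphism. Any extension $w$ of $\nu$ to $\ol F$ is of Gauss type, and $D_w$ surjects onto $P_\nu\times G$. By projectivity and Lemma \ref{lem:witness} there is an admissible section at $w$ of type $\tau$. By \eqref{eq:L} and Lemma \ref{lem:descent} with $\Pi_0=G_L$, its colour depends only on $w$ and $\tau$. The extensions of $\nu$ are conjugate under $G_{L\ol M}$, so the colour depends only on $\nu$ and $\tau$. Denote it by $c_\nu(\tau)$. Conjugation by $\ol\Pi$ gives
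\begin{equation}\label{eq:equiv}
c_{g\nu}(g\tau g^{-1})=c_\nu(\tau)\qquad(g\in P).
\end{equation}
We have to show that $c_\nu(\tau)$ is independent of $\tau$ for every component $\nu$ of $\cC$.

\emph{Step 2: additivity.}
Let $X$ be a basis of $G$ converging to $1$. For a group $B$, let $B^{(X)}$ be the group of finitely supported maps $X\to B$. The continuous homomorphisms $G\to P_\nu$ correspond to the elements of $P_\nu^{(X)}$. We claim that
\[
\Theta_\nu\colon P_\nu^{(X)}\to Q,\qquad\tau\mapsto c_\nu(\tau)-c_\nu(1)
\]
is a homomorphism.

Let $w$ extend $\nu$ and let $E$ be given by Lemma \ref{lem:witness}. Put $B=\ol D_w\cap G_E$, so that $B\to P_\nu$ is surjective. Choose a section $s_1\colon G\to D_w\cap G_E$ of trivial type. For $h\in B^{(X)}$ define a section $s_h$ by $s_h(\sigma)=h(\sigma)s_1(\sigma)$ for $\sigma\in X$. Its type is the image of $h$ in $P_\nu^{(X)}$. By \eqref{eq:b}, the cocycle $b\circ s_h-b\circ s_1$ takes the value $b(h(\sigma))$ at $\sigma\in X$. A cocycle is determined by its values on $X$, so this cocycle is additive in $h$. By Lemma \ref{lem:affine}, the same holds for $c(s_h)-c(s_1)$. This proves the claim.

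\emph{Step 3: nodes.}
Let $e$ be a node with branches on $\nu$ and $\nu'$. We claim that
\begin{equation}\label{eq:node}
c_\nu(\tau)=c_{\nu'}(\tau)\quad\text{for all }\tau\colon G\to P_e.
\end{equation}
Choose an integral affine \'etale neighbourhood $(\Spec R,o)$ of $e$ which is \'etale over $\ol\cO[x,y]/(xy-\mu)$. Embed $\Frac R$ in $\ol F$ over $L\ol M$, and put $I=[0,v(\mu)]$. Restriction identifies the valuations of $\Frac R$ centred at $o$ with those of $L\ol M$ centred at $e$, and also with those of $\ol M(x)$ centred at $x=y=0$. So each cut $\epsilon$ of $I$ defines a unique valuation $\nu_\epsilon$ of $L\ol M$, centred at $e$, under which the value of $x$ realizes $\epsilon$.

The group $P_e\times G$ fixes $\nu_\epsilon$. To see this, let $\mathfrak m$ be the maximal ideal of the henselian local ring of $\cC$ at $e$. The ideal $(x,y)$ is the first Fitting ideal of the module of relative differentials, so it is preserved by each $g\in P_e\times G$. As $g$ also preserves the branches, there are units $\alpha,\beta$ with
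\[
g(x)\equiv\alpha x,\qquad g(y)\equiv\beta y\pmod{\mathfrak m\cdot(x,y)}.
\]
The values $\nu_\epsilon(x)$ and $\nu_\epsilon(y)$ are distinct, because they do not lie in $\Gamma$ and their sum does. The congruences show that $g$ preserves the smaller one. It preserves their sum, so it preserves both. By uniqueness $g$ fixes $\nu_\epsilon$.

For $\rho\in I$ put $\nu_\rho=\nu_\epsilon^\flat$, where $\epsilon$ is a cut immediately above or below $\rho$. If $\rho$ is not an endpoint, both choices give the unique valuation centred at $e$ which induces the Gauss valuation of \ref{para:cuts}. The endpoints give $\nu$ and $\nu'$. Each $\nu_\rho$ is fixed by $P_e\times G$, so $\gamma(\rho)=c_{\nu_\rho}(\tau)$ is defined.

Let $\epsilon$ be a cut of $I$. Choose an extension $w$ of $\nu_\epsilon$ to $\ol F$ with centre $o$ on $R$, and a section $s$ at $w$ of type $\tau$. By Lemma \ref{lem:move}(1), $s$ has a colour. Choose a witness $E$ which contains the finite extension $M_s\cap L\ol M$ of $F$. Then every local section with image in $G_E$ has type $\tau$ and colour $c(s)$. Apply Lemma \ref{lem:move}(2) to $E$, $R$ and $x$. For $\rho\in[\rho^-,\rho^+]$ it gives an admissible section $s'$ with image in $G_E$, at a valuation $w'$ such that $w'^\flat$ extends $\nu_\rho$. Hence $\gamma(\rho)=c(s')=c(s)$. By \ref{para:cuts}, $\gamma$ is constant. This proves \eqref{eq:node}.

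\emph{Step 4: ramification points.}
Let $z$ be a ramification point specializing to $\nu$. We claim that
\begin{equation}\label{eq:leg}
c_\nu(\tau)=c(t(z))\quad\text{for all }\tau\colon G\to P_z.
\end{equation}
Let $x$ be a local equation of the closure of $z$ in $\cC$. It defines an \'etale map from a neighbourhood $\Spec R$ of the specialization of $z$ to $\Spec\ol\cO[x]$. The group $P_z\times G$ preserves the ideal $(x)$ of the local ring, so it fixes the valuations defined by the cuts of $I=[0,+\infty]$. Define $\gamma$ on $I\cap\Gamma$ as in Step 3, and put $\gamma(+\infty)=c(t(z))$. The argument of Step 3 applies, with Lemma \ref{lem:move}(3) at the cut $I^+=\{+\infty\}$. So $\gamma$ is constant, which proves \eqref{eq:leg}.

\emph{Step 5: conclusion.}
Fix $\sigma\in X$, and let $\theta_\nu\colon P_\nu\to Q$ be the restriction of $\Theta_\nu$ to the factor indexed by $\sigma$. By \eqref{eq:equiv}, \eqref{eq:node} and \eqref{eq:leg}, the $\theta_\nu$ satisfy the hypotheses of Lemma \ref{lem:pi1}. So they vanish. As $\sigma$ was arbitrary, $\Theta_\nu=0$ for every component $\nu$.
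\end{proof}

\begin{prop}\label{prop:zero-infty}
We have $c(0)=c(\infty)$.
\end{prop}

\begin{proof}
For $\rho\in\Gamma$, consider the extensions to $\ol F$ of the Gauss valuation of $\ol M(t)$ under which $t$ has value $\rho$. They are of Gauss type and are conjugate under $\ol\Pi$. By Lemma \ref{lem:witness} they carry admissible sections, and by Proposition \ref{prop:gauss} these all have the same colour $\gamma(\rho)$. Put $\gamma(+\infty)=c(0)$ and $\gamma(-\infty)=c(\infty)$.

A cut of $[-\infty,+\infty]$ defines a valuation of $F$ with residue field $\kappa$. Choose an extension $w$ to $\ol F$ and a section $s$ at $w$. Apply Lemma \ref{lem:move} with $x=t$, with $R=\ol\cO$, and with $E$ a witness for $s$. It shows that $\gamma$ equals $c(s)$ on an interval $[\rho^-,\rho^+]$ around the cut. By \ref{para:cuts}, $\gamma$ is constant.
\end{proof}

We now drop the assumptions of \ref{para:setup}.

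\begin{thm}\label{thm:one}
Let $M$ be a test field, and let $Y$ be an $M(t)$-scheme, locally of finite type, which has a point over every test field containing $M(t)$. Then $t\in N_1(Y/M(t))$.
\end{thm}

\begin{proof}
By \ref{para:PAC} and Lemma \ref{lem:exist}, $M$ has a valued extension which is a test field with non-trivial valuation, with free absolute Galois group, and with residue field regular over $\kappa$. By Theorem \ref{thm:kuh}(1) and Lemma \ref{lem:classes}(2) we may replace $M$ by this field.

Let $F=M(t)$, and let $n$ be the degree of a closed point of $Y$. The group $Q=F^\times/(M^\times\cdot N_1(Y/F))$ is killed by $n$. Define $c$ by sending $\infty$ to the neutral element and each closed point of the affine line to the class of its monic polynomial. Then $c(\divi f)$ is the class of $f$, so \eqref{eq:c} holds. Proposition \ref{prop:zero-infty} gives $t\in M^\times\cdot N_1(Y/F)$.

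It remains to remove the constant. Apply this conclusion to $F'=M(t')$, where $t'^{\,2n}=-t$. We get $t'=a\beta$ with $a\in M^\times$ and $\beta\in N_1(Y_{F'}/F')$. Then
\[
t=N_{F'/F}(t')=a^{2n}N_{F'/F}(\beta)\in N_1(Y/F).\qedhere
\]
\end{proof}

\section{Norm groups over function fields}\label{sec:main}

In this section $k$ is a perfect field such that $k_\ell$ is a test field for every prime $\ell$. By \ref{para:PAC}, this holds if $k$ is finite or perfect PAC, using the trivial valuation. It also holds for the fixed field in $\ol\Q_p$ of a lift of Frobenius.

\begin{thm}\label{thm:criterion}
Let $F=k(t_1,\dots,t_q)$, and let $Y$ be an $F$-scheme, locally of finite type, which has a zero-cycle of degree one over every test field containing $F$. Then $\{t_1,\dots,t_q\}\in N_q(Y/F)$.
\end{thm}

\begin{proof}
By \eqref{eq:Ym} we may replace $Y$ by $Y^{(1)}$. So we assume that $Y$ has a point over every test field containing $F$, and we argue by induction on $q$. If $q=0$, then $Y(k_\ell)\neq\emptyset$ for all $\ell$, so $Y$ has index one.

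Let $q\ge1$, and put $F_0=k(t_1,\dots,t_{q-1})$ and $t=t_q$. By Lemma \ref{lem:classes}(2), the class of extensions $E/F_0$ with $t\in N_1(Y_{E(t)}/E(t))$ is existential. By Theorem \ref{thm:one} it contains all test fields over $F_0$. By induction, $\{t_1,\dots,t_{q-1}\}=\sum_jN_{E_j/F_0}(\beta_j)$ for finite extensions $E_j$ in this class. Therefore
\[
\{t_1,\dots,t_q\}=\sum_jN_{E_j(t)/F}\bigl(\beta_j\cdot\{t\}\bigr).
\]
By the projection formula, $\beta_j\cdot\{t\}$ lies in $N_q(Y_{E_j(t)}/E_j(t))$.
\end{proof}

From now on $K/k$ is finitely generated of transcendence degree $d$. Finite extensions of $K$ are fields of the same kind.

\begin{prop}\label{prop:general}
Let $0\le q\le d$, and let $Z$ be a $K$-scheme locally of finite type. Suppose that $Z(K')\neq\emptyset$ for every extension $K'/K$ which has transcendence degree $d-q$ over a test field whose absolute Galois group is pro-$\ell$ for some $\ell$. Then $N_q(Z/K)=K_q(K)$.
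\end{prop}

\begin{proof}
The group $K_q(K)$ is generated by the symbols $\{t_1,\dots,t_q\}$ whose entries are algebraically independent over $k$. Indeed, let $t_j$ be the first entry which is algebraic over $k(t_1,\dots,t_{j-1})$. Write $t_j=(t_jf)/f$ with $f\in K$ transcendental over that field, and continue with the two resulting symbols.

Fix such a generator and put $F=k(t_1,\dots,t_q)$. Let $Y$ represent the class of Lemma \ref{lem:classes}(3). If $M\supset F$ is a test field, then $Y(M_\ell)\neq\emptyset$ for every $\ell$ by hypothesis, so $Y_M$ has index one. Theorem \ref{thm:criterion} gives $\{t_1,\dots,t_q\}\in N_q(Y/F)$. By base change, this group maps into $N_q(Z/K)$.
\end{proof}

\begin{thm}\label{thm:strong}
Let $Z$ be a proper $K$-scheme and $\cE$ a coherent sheaf on $Z$. Then
\[
\chi(Z,\cE)\cdot K_d(K)\subset N_d(Z/K).
\]
\end{thm}

\begin{proof}
Put $m=\chi(Z,\cE)$. An algebraic extension of a test field with pro-$\ell$ Galois group is again such a field. By Proposition \ref{prop:index}, the scheme $Z^{(m)}$ therefore satisfies the hypothesis of Proposition \ref{prop:general} with $q=d$. We conclude by \eqref{eq:Ym}.
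\end{proof}

\begin{thm}\label{thm:KK}
The field $K$ is $C_i^q$ if $i+q\ge d+1$. The converse holds if $k$ is not algebraically closed.
\end{thm}

\begin{proof}
Let $Z\subset\PP^r_K$ be a hypersurface of degree $e$ with $e^i\le r$, where $i+q\geq d+1$. Suppose first that $q\le d$. A field of transcendence degree $d-q$ over a $C_1$ field is $C_{d-q+1}$, by the theorem of Lang and Nagata \cite{Nag}. Hence Propositions \ref{prop:index} and \ref{prop:general} give $N_q(Z/K)=K_q(K)$.

If $q\geq d+1$, then all norm maps to $K_q(K)$ are surjective, as is well known. Indeed, their cokernels have finite exponent. Modulo a prime different from the characteristic, the norm is surjective by the norm residue theorem, since $K$ has cohomological dimension at most $d+1$. In characteristic $p$, the group $K_q(K)/p$ embeds in $\Omega^q_K=0$ by the theorem of Bloch--Gabber--Kato \cite[Chapter 9]{GS}.

The converse follows from the usual normic forms. Suppose that $i+q\le d$ and $G_k\neq1$. As $G_k$ is torsion-free, no finite extension of $k$ is algebraically closed. After replacing $k$ and $K$ by finite extensions, we may therefore assume that $k$ has a cyclic extension of prime degree $\ell$, with norm form $\mathrm{Nm}$, and that a model of $K$ has a smooth $k$-point. Local parameters at this point give an embedding $K\subset k(\!(t_1)\!)\cdots(\!(t_d)\!)$. Let $Z$ be the hypersurface
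\[
\sum_{0\le j_1,\dots,j_i<\ell}t_1^{j_1}\cdots t_i^{j_i}\,\mathrm{Nm}(x_{j_1,\dots,j_i})=0.
\]
It has degree $\ell$ in $\ell^{i+1}>\ell^i$ variables. If $\{t_{d-q+1},\dots,t_d\}$ were in $N_q(Z/K)$, then taking $q$ residues would show that $Z$ has index one over $k(\!(t_1)\!)\cdots(\!(t_{d-q})\!)$. Consider an extension of this field of degree prime to $\ell$, with its valuation of rank $d-q$ and value group $\Delta$. The residue degree and the ramification index are prime to $\ell$. So $\mathrm{Nm}$ stays anisotropic, its non-zero values have valuation in $\ell\Delta$, and the monomials $t_1^{j_1}\cdots t_i^{j_i}$ have distinct valuations modulo $\ell\Delta$. Hence $Z$ has no point over such an extension, and $K$ is not $C_i^q$.
\end{proof}

\begin{thebibliography}{CTM04}

\bibitem[CTM04]{CTM} J.-L. Colliot-Th\'el\`ene and D. Madore, \emph{Surfaces de del Pezzo sans point rationnel sur un corps de dimension cohomologique un}, J. Inst. Math. Jussieu \textbf{3} (2004).

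\bibitem[FJ08]{FJ} M. Fried and M. Jarden, \emph{Field arithmetic}, third edition, Springer, 2008.

\bibitem[Gam25]{Gam} F. Gambardella, \emph{Kato--Kuzumaki's properties for function fields over higher local fields}, arXiv:2504.13100.

\bibitem[GK26]{GK} F. Gambardella and K. Kartas, \emph{Transfer principles and the Kato--Kuzumaki conjecture}, arXiv:2603.01815.

\bibitem[GS17]{GS} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, second edition, Cambridge University Press, 2017.

\bibitem[Izq18]{Izq} D. Izquierdo, \emph{On a conjecture of Kato and Kuzumaki}, Algebra Number Theory \textbf{12} (2018).

\bibitem[ILA24]{ILA} D. Izquierdo and G. Lucchini Arteche, \emph{On Kato and Kuzumaki's properties for the Milnor $K_2$ of function fields of $p$-adic curves}, Algebra Number Theory \textbf{18} (2024).

\bibitem[Jou83]{Jou} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. 42, Birkh\"auser, 1983.

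\bibitem[Kar24]{Kar} K. Kartas, \emph{On geometrically $C_1$ fields}, arXiv:2407.19986.

\bibitem[KK86]{KK} K. Kato and T. Kuzumaki, \emph{The dimension of fields and algebraic $K$-theory}, J. Number Theory \textbf{24} (1986).

\bibitem[KS83]{KS} K. Kato and S. Saito, \emph{Unramified class field theory of arithmetical surfaces}, Ann. of Math. \textbf{118} (1983).

\bibitem[KK05]{KnK} H. Knaf and F.-V. Kuhlmann, \emph{Abhyankar places admit local uniformization in any characteristic}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005).

\bibitem[Kuh16]{Kuh} F.-V. Kuhlmann, \emph{The algebra and model theory of tame valued fields}, J. reine angew. Math. \textbf{719} (2016).

\bibitem[Mer91]{Mer} A. Merkurjev, \emph{Simple algebras and quadratic forms}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{55} (1991).

\bibitem[Nag57]{Nag} M. Nagata, \emph{Note on a paper of Lang concerning quasi algebraic closure}, Mem. Coll. Sci. Univ. Kyoto Ser. A \textbf{30} (1957).

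\bibitem[Ray70]{Ray} M. Raynaud, \emph{Anneaux locaux hens\'eliens}, Lecture Notes in Math. 169, Springer, 1970.

\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[Tem10]{Tem} M. Temkin, \emph{Stable modification of relative curves}, J. Algebraic Geom. \textbf{19} (2010).

\bibitem[Wit15]{Wit} O. Wittenberg, \emph{Sur une conjecture de Kato et Kuzumaki concernant les hypersurfaces de Fano}, Duke Math. J. \textbf{164} (2015).

\end{thebibliography}

\end{document}
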